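# The typical point of a Liouville quantum gravity geodesic: zero–one law, local limit and thickness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bhatia and Kavvadias proved that several extremal statistics are deterministic along Liouville quantum gravity (LQG) geodesics. They left open the average thickness along a geodesic and the existence of a local limit around a typical point. For every $\gamma\in(0,2)$ we prove a zero–one law for all germ events at length-typical points, and convergence in total variation to a scale-invariant limit. We show that the typical thickness exists and is deterministic, and we identify it, for almost every parameter, with the derivative of the distance exponent. We also prove that the box-counting dimension of every geodesic exists and equals its Hausdorff dimension.

## 1. Introduction

Fix $\gamma\in(0,2)$. Let $d_\gamma$ be the dimension of $\gamma$-LQG, and put $\xi=\gamma/d_\gamma$ and $Q=2/\gamma+\gamma/2$. Let $h$ be a whole-plane Gaussian free field (GFF), with circle averages $h_r(z)$ and LQG metric $D_h$. We write $B_r(z)$ for open Euclidean discs, and $B_r=B_r(0)$.

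A *geodesic* is a $D_h$-isometric map $P:[0,T]\to\mathbb C$ with $T>0$, identified with its image. Its *length measure* $\mu_P$ is the image of Lebesgue measure. A *bulk segment* is a restriction $P|_{[s,t]}$ with $0<s<t<T$. As in [BK26], $\mathcal T^\alpha$ is the set of $z$ at which $h_r(z)/\log(1/r)$ has lower limit $\alpha$ (if $\alpha\ge0$) or upper limit $\alpha$ (if $\alpha<0$).

### Previous results

Gwynne, Pfeffer and Sheffield [GPS20] proved zero–one laws for dimensions of geodesics started at a fixed point. The strongest known result is the following.

**Theorem (Bhatia–Kavvadias [BK26]).** *Fix $\alpha\in[-2,2]$. Almost surely, the following statistics take the same deterministic values on every bulk segment of every geodesic:*

- *the Euclidean Hausdorff dimension $\Delta^{\rm Euc}$;*
- *the Euclidean and $D_h$-Hausdorff dimensions $\Delta^{\rm Euc}_\alpha,\Delta^{\rm LQG}_\alpha$ of the intersection with $\mathcal T^\alpha$;*
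- *the optimal upper and lower Hölder exponents;*
- *the largest and smallest thickness encountered.*

These statistics are extremal. The authors point out that their method gives no information on the average thickness, for which they refer to [DDG21, Problem 5.3]; see also the discussion after [MS21, Problem 9.2]. They also raise the question of whether zooming in on a geodesic gives a scale-invariant limit with trivial tail.

Such limits were known for the Brownian map as a metric space [Mou24] and for the directed landscape [DSV22]. For LQG, [BBG24] proves convergence of empirical environments along the infinite geodesic, in windows whose size is proportional to the distance from the origin. It was also known that $\Delta^{\rm Euc}>1$ [FG24] and that the upper box dimension of geodesics is less than $2$ [MQ20].

### New results

Let $\Omega$ be the set of pairs $(\phi,K)$, where $\phi$ is a distribution on $\mathbb C$ modulo constants and $K\subset\mathbb C$ is closed. Let $\mathcal F_R$ be the $\sigma$-algebra generated by the restriction of the pair to $B_R$. Elements of $\mathcal F_0=\bigcap_{R>0}\mathcal F_R$ are called *germ events*. Define
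$$\Theta_s(\phi,K)=(\phi(s\,\cdot),K/s),\qquad X^P_z=(h(z+\cdot),P-z).$$

**Theorem 1 (zero–one law).** *For every germ event $A$ there is $\tau(A)\in\{0,1\}$ such that almost surely, for every geodesic $P$, we have $\mathbf 1_A(X^P_z)=\tau(A)$ for $\mu_P$-a.e. $z$.*

**Theorem 2 (local limit).** *There is a unique probability measure $m$ on $\Omega$ that is invariant under every $\Theta_s$ and equals $\tau$ on $\mathcal F_0$. Let $P$ be any random geodesic, and let $z$ be a random point whose conditional law given $(h,P)$ is absolutely continuous with respect to $\mu_P$. As $s\to0$, the law of $\Theta_sX^P_z$ converges to $m$ in total variation on every $\mathcal F_R$.*

**Theorem 3 (typical thickness).** *There is a deterministic $\alpha_*\in[-2,2]$ such that, with $\delta_*=\xi(Q-\alpha_*)$, the following hold almost surely for every geodesic $P$.*

*(a) For a.e. $t$, writing $z=P(t)$,*
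$$\lim_{r\to0}\frac{h_r(z)}{\log(1/r)}=\alpha_*,\qquad \lim_{r\to0}\frac{\log\mu_P(B_r(z))}{\log r}=\delta_*,\qquad \lim_{t'\to t}\frac{\log|P(t')-P(t)|}{\log|t'-t|}=\frac1{\delta_*}.$$

*(b) For each $\varepsilon>0$, the set of $z\in P$ with $\limsup_{r\to0}|h_r(z)/\log(1/r)-\alpha_*|>\varepsilon$ has $D_h$-Hausdorff dimension at most $1-c(\varepsilon)$, where $c(\varepsilon)>0$ is deterministic.*

*Consequently the constants of [BK26] satisfy*
$$\Delta^{\rm LQG}_{\alpha_*}=1,\qquad \Delta^{\rm LQG}_{\alpha}<1\ \text{ for }\alpha\ne\alpha_*,\qquad \Delta^{\rm Euc}_{\alpha_*}=\delta_*.\tag{1.1}$$

By [DG20], the map $\gamma\mapsto\xi$ is continuous and strictly increasing, $d_\gamma\to2$ as $\gamma\to0$, and $d_{\sqrt{8/3}}=4$. So we may regard $\alpha_*$ and $\Lambda=\xi Q$ as functions of $\xi$.

**Theorem 4 (formula for the thickness).** *The function $\Lambda$ is Lipschitz, and at every $\xi$,*
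$$\Lambda(\xi+\theta)\le\Lambda(\xi)+\alpha_*(\xi)\,\theta+o(|\theta|)\qquad(\theta\to0).$$
*Hence $\alpha_*=d(\xi Q)/d\xi$ and $\delta_*=-\xi^2\,dQ/d\xi$ wherever the derivative exists, in particular for a.e. $\xi$. For every $\gamma\in(0,2)$,*
$$\frac{2+\gamma^2/2}{d_\gamma}=1+\int_0^{\gamma/d_\gamma}\alpha_*(\xi)\,d\xi.$$
*In particular $\int_0^{1/\sqrt6}\alpha_*(\xi)\,d\xi=-1/6$.*

**Theorem 5 (box dimension).** *Almost surely, the Euclidean box-counting dimension of every geodesic, endpoints included, exists and equals $\Delta^{\rm Euc}$.*

We do not compute $\alpha_*$ explicitly; by Theorem 4, doing so for all $\xi$ would determine $d_\gamma$. Nor do we prove that $\Lambda$ is differentiable everywhere.

### Method

We reveal the field from the outside towards a point sampled from the length measure. At most scales we bound the conditional law of what remains both from below and from above, uniformly in what has been revealed. The lower bound gives Theorem 1, and the upper bound produces $m$.

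The device of steering a geodesic with bump functions on tubes is due to Gwynne and Miller [GM21] and is also used in [BK25]. The control of harmonic parts across scales follows [MQ20]. Measuring one path with two values of $\xi$ is an idea from [DG20, GP19], recently refined in [CC26].

## 2. Preliminaries

We use the following known results.

**(I1) Axioms** [GM21, DFGPS20]. $D_h$ is a boundedly compact length metric inducing the Euclidean topology. For open $U$, the internal metric $D_h(\cdot,\cdot;U)$ is determined by $h|_U$. Adding a continuous function $f$ to $h$ multiplies the length element by $e^{\xi f}$. For fixed $x$ and $r$, a.s. $D_h(x+ru,x+rv)=r^{\xi Q}D_{h(x+r\cdot)}(u,v)$.

**(I2) Moments** [DFGPS20, Proposition 3.1]. Let $K_1,K_2$ be disjoint compact connected non-singleton subsets of a connected open set $U$. Then $D_h(K_1,K_2;U)$ has finite moments of all positive and negative orders.

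**(I3) Strong confluence** [BK25, Theorem 2 and Proposition 6]. Almost surely, if geodesics $P_n$ converge to a geodesic $P$ in the Hausdorff sense, then $P_n\triangle P$ is eventually contained in any given neighbourhood of the endpoints of $P$. Moreover, every bulk segment is contained in the interior of a geodesic between rational points.

**(I4) Cameron–Martin.** Let $\mathring g$ be a zero-boundary GFF, and let $f$ be smooth and compactly supported in its domain. The laws of $\mathring g$ and $\mathring g+f$ are equivalent, and for $\Phi\ge0$,
$$\mathbb E\,\Phi(\mathring g+f)\le e^{\|f\|_\nabla^2/2}\,\mathbb E[\Phi(\mathring g)^2]^{1/2}.$$
The equivalence also holds for the whole-plane GFF modulo constants.

The next lemma is proved for points in [MQ20].

**Lemma 6.** *For fixed disjoint nonempty compact sets $K_1,K_2$, the shortest path from $K_1$ to $K_2$ is a.s. unique.*

*Proof.* Fix $f\in C_c^\infty$. The function $G(t)=D_{h+tf}(K_1,K_2)$ is locally Lipschitz. If $P$ is a minimizer for $h+tf$, then $G(t+s)\le\int e^{\xi sf}d\mu_P$, with equality at $s=0$. So whenever $G'(t)$ exists, all minimizers satisfy $\xi\int f\,d\mu_P=G'(t)$. By Fubini and (I4), a.s. all minimizers for $h$ give the same value of $\int f\,d\mu_P$. Taking a countable dense set of $f$ shows that they have the same length measure, and hence the same image. ∎

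### Dyadic squares

Dyadic squares are half-open, and $\square=[-\frac12,\frac12)^2$. For a square $S$ with centre $x_S$ and side $r$, put
$$H_S=h_{8r}(x_S),\qquad g_S=h(x_S+r\,\cdot)-H_S,\qquad w_S=r^{\xi Q}e^{\xi H_S}.$$
The law of $g_S$ does not depend on $S$, and $D_h(x_S+ru,x_S+rv)=w_SD_{g_S}(u,v)$.

Let $\ell(g)=D_g(\partial B_1,\partial B_2)$. Let $L(g)$ be the infimum of the $D_g$-lengths of Jordan curves in $B_2\setminus\overline{B_1}$ that surround $B_1$. By (I2), $1/\ell(g_S)$ and $L(g_S)$ have all positive moments; for $L$, join crossings of four rectangles.

A geodesic $P$ with endpoints outside $B_{2r}(x_S)$ must meet each of the corresponding curves around $B_r(x_S)$ before its first and after its last visit to that disc. Therefore
$$\operatorname{diam}\{t:P(t)\in B_r(x_S)\}\le w_SL(g_S).\tag{2.1}$$

The supremum of $|h_s(z)-H_S|$ over $|z-x_S|\le10r$ and $s\in[r/10,10r]$ has a fixed law with a Gaussian tail. Also, $H_S$ is Gaussian with variance $\log(1/r)+O(1)$. By Borel–Cantelli, almost surely, uniformly over dyadic squares in a bounded set and over such $z$ and $s$, as $r\to0$,
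$$L(g_S)+\frac1{\ell(g_S)}\le r^{-o(1)},\qquad h_s(z)=H_S+o(\log\tfrac1r),\qquad |H_S|\le(2+o(1))\log\tfrac1r.\tag{2.2}$$

**Lemma 7.** *Almost surely, for every geodesic $P$, uniformly over $z=P(t)$ in a bulk segment, as $\varrho\to0$,*
$$\mu_P(B_\varrho(z))=\varrho^{\xi Q+o(1)}e^{\xi h_\varrho(z)}.$$
*The same estimate holds for $|t'-t|$ whenever $|P(t')-z|=\varrho$.*

*Proof.* If $S\ni z$ has side $r\in[4\varrho,8\varrho)$, then $\overline{B_\varrho(z)}\subset B_r(x_S)$, so both quantities are at most $w_SL(g_S)$ by (2.1). If $S\ni z$ has side $r\in(\varrho/6,\varrho/3]$, then $B_{2r}(x_S)\subset B_\varrho(z)$, so both are at least $w_S\ell(g_S)$. Now apply (2.2). ∎

## 3. Most scales are good

Fix $a\ne b$. Let $\Gamma$ be the geodesic from $a$ to $b$, and write $\mu=\mu_\Gamma$ and $X_z=X^\Gamma_z$. Put $U_S=B_{8r}(x_S)$; these discs are nested along nested dyadic squares.

Fix a dyadic square $S_0$ with $a,b\notin\overline{U_{S_0}}$. Countably many such squares cover $\mathbb C\setminus\{a,b\}$, and finitely many cover any compact subset of it. Our theorems do not depend on the additive constant of $h$, so we normalize $h$ on a circle surrounding $\overline{U_{S_0}}$. A constant is called *universal* if it does not depend on $a$, $b$ or $S_0$.

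For dyadic $S\subset S_0$, let $\mathcal H_S=\sigma(h|_{\mathbb C\setminus U_S})$. By the Markov property, $h=\mathfrak h_S+\mathring h_S$. Here $\mathfrak h_S$ is $\mathcal H_S$-measurable and harmonic in $U_S$, with $\mathfrak h_S(x_S)=H_S$, and $\mathring h_S$ is a zero-boundary GFF in $U_S$ independent of $\mathcal H_S$. Put
$$Y_S=r\sup_{B_{7r}(x_S)}|\nabla\mathfrak h_S|.$$

Let $\mathring{\mathbb P}$ be the law of the zero-boundary GFF in $B_8$. Multiply the harmonic part by a cutoff function and apply (I4). This shows that the law of $g_S$ is equivalent to $\mathring{\mathbb P}$ after restriction to $B_6$. It also shows that, for $\Phi\ge0$ depending only on this restriction,
$$\mathbb E[\Phi(g_S)\mid\mathcal H_S]\le C_M\,\mathring{\mathbb E}[\Phi^2]^{1/2}\quad\text{on }\{Y_S\le M\}.\tag{3.1}$$
We have $\mathring{\mathbb E}L^2<\infty$, since on the independent event $\{Y_S\le M\}$ the harmonic part changes $L$ by a bounded factor.

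Define
$$\mathsf{Near}_S=\big\{D_h(a,b)\ge D_h(a,\overline{B_r(x_S)})+D_h(b,\overline{B_r(x_S)})\big\}.$$
This event holds if $\Gamma$ meets $S$. Any path from $a$ to $b$ through $\overline{B_r(x_S)}$ has length at least the right side. So the event is unchanged if $D_h(a,b)$ is replaced by the internal distance outside that disc. Thus **$\mathsf{Near}_S$ is determined by the field outside $\overline{B_r(x_S)}$**. In particular, it belongs to $\mathcal H_{S'}$ for every $S'\subset S$ at least six generations below $S$.

Call $S$ **$M$-good** if $Y_S\le M$ and $\mathbb P(\mathsf{Near}_S\mid\mathcal H_S)\ge1/M$. This event belongs to $\mathcal H_S$.

### The rooted measure

Squares $S_0$ with $\mathbb E\mu(S_0)=0$ can be ignored. For the others, define
$$\widehat{\mathbb P}(dh,dz)=\frac{\mathbf 1_{S_0}(z)\,\mu(dz)\,\mathbb P(dh)}{\mathbb E\mu(S_0)}.$$
Let $S_k$ be the generation-$k$ subsquare of $S_0$ containing $z$. We write $r_k,x_k,H_k,Y_k$ for the associated quantities.

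Let $\mathcal G_k$ consist of the sets $\bigcup_S E_S\times S$, where $S$ runs over generation $k$ and $E_S\in\mathcal H_S$. This is a filtration, and
$$\widehat{\mathbb P}(E\mid\mathcal G_k)=\frac{\mathbb E[\int_S\mathbf 1_E\,d\mu\mid\mathcal H_S]}{\mathbb E[\mu(S)\mid\mathcal H_S]}\quad\text{on }\{S_k=S\}.\tag{3.2}$$

The filtration generates $(h,z)$ up to null sets. Indeed, let $\chi$ be a bump function equal to $1$ on $B_9$, and let $\chi_k=\chi((\cdot-x_k)/r_k)$. For a test function $f$, the variable $(h,f(1-\chi_k))$ is $\mathcal G_k$-measurable. It converges to $(h,f)$, because $h\in H^{-1/2}_{\rm loc}$ and $\|f\chi_k\|_{H^{1/2}}\to0$.

Finally, fix a smooth radial probability density $\psi$ supported in $\{\frac12<|v|<1\}$. Define the $\mathcal F_1$-measurable function
$$F(\phi,K)=\int(\phi(v/2)-\phi(v))\,\psi(v)\,dv,$$
and put $F_k(z)=F(\Theta_{r_k}X_z)$.

**Lemma 8.** *There is a universal $C_0$, and for each $\varepsilon>0$ a universal $M$, such that outside an event of $\widehat{\mathbb P}$-probability $O(e^{-n})$,*
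$$\sum_{k<n}\big(Y_k^2+(H_{k+1}-H_k)^2+F_k(z)^2\big)\le C_0n,\tag{3.3}$$
*and at most $\varepsilon n$ of the squares $S_0,\dots,S_{n-1}$ are not $M$-good.*

*Proof.* By (2.1), $\mu(S_0)\in L^2$. By Cauchy–Schwarz, it suffices to show that the conclusions hold for all $z\in\Gamma\cap S_0$ outside an event of $\mathbb P$-probability $O(e^{-2n})$.

Fix a deterministic chain $S_0\supset\dots\supset S_{n+5}$. Put $u_k=\mathfrak h_{S_{k+1}}-\mathfrak h_{S_k}$ and
$$Z_k=r_{k+1}\sup_{B_{7r_{k+1}}(x_{k+1})}|\nabla u_k|+|u_k(x_{k+1})|+\sup_{z\in S_{k+6}}|F_k(z)|.$$
By the mean value property, $\mathfrak h_{S_k}$ does not contribute to $F_k$. So $Z_k$ is a function of $\mathring h_{S_k}$ and is independent of $\mathcal H_{S_k}$. It is $\mathcal H_{S_{k+6}}$-measurable, because $F_k(z)$ depends only on the field outside $B_{r_k/4}(z)$.

Each $Z_k$ has one of finitely many laws, all with Gaussian tails by Fernique's theorem. The variable $Y_0$ also has a fixed law with a Gaussian tail. Hölder's inequality over residue classes modulo $6$ gives universal $c,C$ with
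$$\mathbb E\exp\Big(cY_0^2+c\sum_{k<n}Z_k^2\Big)\le C^n.$$
We have $Y_{k+1}\le Y_k/2+Z_k$ and $|H_{k+1}-H_k|\le Y_k+Z_k$. Hence the sum in (3.3) is at most a constant times $Y_0^2+\sum_{k<n} Z_k^2$. A union bound over the $4^{n+5}$ chains proves (3.3) for large $C_0$.

By (3.3), at most $\varepsilon n/2$ indices have $Y_k>M$ when $M$ is large. Now consider
$$E_k=\mathsf{Near}_{S_k}\cap\{\mathbb P(\mathsf{Near}_{S_k}\mid\mathcal H_{S_k})<1/M\}.$$
This event lies in $\mathcal H_{S_{k+6}}$ and has conditional probability at most $1/M$ given $\mathcal H_{S_k}$. If more than $\varepsilon n/2$ of the $E_k$ occur, then at least $\varepsilon n/12$ occur in one residue class modulo $6$. Summing over chains and sets of indices, this has probability at most $4^{n+5}2^nM^{-\varepsilon n/12}$, which is $O(e^{-2n})$ for large $M$. Since every $\mathsf{Near}_{S_k}$ holds when $z\in\Gamma$, the lemma follows. ∎

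## 4. A lower bound at good squares

**Proposition 9.** *For each $M$ there is a universal $c>0$ with the following property. For every germ event $A$ and every dyadic $r$, there is a choice $A_r\in\{A,A^c\}$, depending only on $(A,r,M)$, such that for each dyadic $S\subset S_0$ of side $r$,*
$$\mathbb E\big[\mu\{z\in S:X_z\in A_r\}\mid\mathcal H_S\big]\ge c\,w_S\quad\text{on }\{S\text{ is $M$-good}\}.$$

*Proof.* Rescale $S$ to $\square$. Write $g=g_S$ and $D=D_g$, and keep the names $a,b$ for the rescaled endpoints, which lie outside $\overline{B_8}$. We work on the event that $S$ is $M$-good. All constants below depend only on $M$ and $\gamma$.

**Step 1: decoupling.** We claim that there is $p>0$ such that
$$\mathbb P(\mathsf{Near}_S\cap G\mid\mathcal H_S)\ge p\tag{4.1}$$
for every event $G$ determined by $g|_{B_{1/2}}$ with $\mathring{\mathbb P}(G)\ge1/4$.

Condition further on the field outside $B_1$, which determines $\mathsf{Near}_S$. In $B_1$, the field is then a zero-boundary GFF plus a harmonic function $\mathfrak g$. Choose $M'$ so that $\{\sup_{B_{3/4}}|\mathfrak g|>M'\}$ has probability at most $1/(2M)$ given $\mathcal H_S$, and at most $1/8$ under $\mathring{\mathbb P}$.

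Since $\mathring{\mathbb P}(G)\ge1/4$, some $\mathfrak g$ bounded by $M'$ on $B_{3/4}$ gives $G$ conditional probability at least $1/8$. By (I4) with a cutoff, every such $\mathfrak g$ then gives $G$ conditional probability at least a constant $c'>0$. So (4.1) holds with $p=c'/(2M)$.

**Step 2: a regularity event.** We construct an event $\mathsf R=\mathsf R_1\cap\mathsf R_2\cap\mathsf R_3$, determined by $g|_{B_5}$, whose $\mathring{\mathbb P}$-probability is as close to $1$ as we wish. By (3.1), we can then arrange that
$$\mathring{\mathbb P}(\mathsf R)\ge1/2,\qquad\mathbb P(\mathsf R^c\mid\mathcal H_S)\le p/2.\tag{4.2}$$

Let $\mathsf R_1$ be the event that for all $u\in\overline{B_3}$ and $s\in(0,1]$,
$$D(u,\partial B_s(u))\ge\omega_-(s),\qquad\sup_{|v-u|\le s}D(u,v;B_5)\le\omega_+(s).$$
Here $\omega_\pm$ are deterministic positive functions with $\omega_+(0+)=0$. By continuity of the metric, they can be chosen to make $\mathsf R_1$ as likely as desired. Now make the following deterministic choices, in order.

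1. Put $c_0=\omega_-(1)$. Choose $\eta<1/2$ with $\omega_+(2\eta)\le c_0$, and put $\kappa=\min(c_0,\omega_-(\eta))/10$.
2. Choose $\eta'\le\eta$ with $\omega_+(\eta')\le\kappa$, and a finite $\eta'$-net of $\partial B_2$.
3. For each ordered pair $x'\ne y'$ of net points, choose disjoint arcs $I'$ from $x'$ to $-1$ and $J'$ from $y'$ to $1$ in $\{1\le|w|\le2\}$. Require that each meets $\{|w|\ge3/2\}$ in a single radial segment.
4. Choose $\beta<1/8$ smaller than all the Euclidean distances $\operatorname{dist}(I',J'\cup[0,1])$ and $\operatorname{dist}(J',I'\cup[-1,0])$.
5. Choose $\rho<1/8$ with $\omega_+(2\rho)<\min(\kappa,\omega_-(\beta))$. Put $I=I'\cup[-1,-\rho]$ and $J=J'\cup[\rho,1]$.

Let $\sigma$ be the shortest path from $I_0=[-\frac18,-\rho]$ to $J_0=[\rho,\frac18]$, which is unique by Lemma 6. Let $\sigma^\circ$ be its middle third. The event
$$G_0=\{D(I_0,J_0)<D(I_0,\partial B_{1/4})\}$$
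is determined by $g|_{B_{1/2}}$. On $G_0$, the path $\sigma$ lies in $B_{1/4}\subset\square$ and is also determined by $g|_{B_{1/2}}$.

On $\mathsf R_1$ we have $D(-\rho,\rho)<\min(\kappa,\omega_-(\beta))$. So $G_0$ holds and $D(I,J)<\kappa$. Moreover, a shortest path from $I$ to $J$ has endpoints less than $\beta$ apart, so it joins $I_0$ to $J_0$. Thus **on $\mathsf R_1$, the shortest path from $I$ to $J$ is $\sigma$, for every pair $(x',y')$**. Its length is at least $\omega_-(\rho)$.

Write $I^\delta$ for the closed Euclidean $\delta$-neighbourhood of $I$. Take $\delta<1/2$ with $\omega_+(\delta)\le\kappa$ and $I^\delta\cap J^\delta=\emptyset$ for all pairs. Let $\mathsf R_2$ be the event that $\mathsf R_1$ holds and that, for all pairs:

- $\sigma^\circ$ is disjoint from $I^\delta\cup J^\delta$;
- every $D$-geodesic joining $I^\delta$ to $J^\delta$ with length at most $D(I,J)+4\omega_+(\delta)$ contains $\sigma^\circ$.

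Paths starting in $I^\delta$ with length at most $5\kappa$ cannot leave $B_4$, so $\mathsf R_2$ is determined by $g|_{B_5}$.

Almost surely on $\mathsf R_1$, both conditions hold for all small $\delta$. The first holds because $\sigma$ meets $I\cup J$ only at its endpoints. If the second failed along a sequence $\delta\to0$, then by Arzelà–Ascoli a subsequence of counterexamples would converge to a shortest path from $I$ to $J$. That path is $\sigma$, which contradicts (I3). Fix $\delta$ so small that $\mathsf R_1\setminus\mathsf R_2$ is as unlikely as required.

Let $\mathsf R_3$ be the event that, for all pairs, the diameter of $I$ in the internal metric of $\operatorname{int}I^{\delta/2}$ is at most $e^{\xi\lambda}\omega_+(\delta)$, and likewise for $J$. Taking $\lambda$ large completes the construction of $\mathsf R$.

For each pair, fix a smooth $f\le0$ that equals $-\lambda$ on $I^{\delta/2}\cup J^{\delta/2}$ and vanishes outside $I^\delta\cup J^\delta$. Then $D_{g+f}\le D$, and on $\mathsf R$ the $D_{g+f}$-diameters of $I$ and $J$ are at most $\omega_+(\delta)\le\kappa$.

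**Step 3: steering.** We claim that on $\mathsf{Near}_S\cap\mathsf R$, for one of these finitely many $f$, the $D_{g+f}$-geodesic from $a$ to $b$ contains $\sigma^\circ$.

Let $x,y\in\partial B_2$ attain $t_a=D(a,\overline{B_2})$ and $t_b=D(b,\overline{B_2})$. The event $\mathsf{Near}_S$ gives
$$D(a,b)\ge t_a+t_b+2c_0.\tag{4.3}$$
Let $x',y'$ be net points within $\eta'$ of $x,y$. They are distinct by (4.3). Take the corresponding $I,J,f$. Travelling from $a$ through $x,x',I,J,y',y$ to $b$ gives
$$D_{g+f}(a,b)\le t_a+t_b+5\kappa.\tag{4.4}$$

Next we show that $D(b,I)\ge t_b+10\kappa$. Let $w\in I$. If $|w|\le2-\eta$, then $D(b,w)\ge t_b+\omega_-(\eta)$. Otherwise $|w-x|\le2\eta$, so $D(x,w)\le c_0$, and (4.3) gives $D(b,w)\ge t_b+c_0$. In the same way, $D(a,J)\ge t_a+10\kappa$.

A path from $a$ to $b$ that meets $I^\delta$ but not $J^\delta$ therefore has $D_{g+f}$-length at least
$$D(a,I^\delta)+D(b,I^\delta)\ge t_a+t_b+8\kappa.$$
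The same bound holds with $I$ and $J$ exchanged. By (4.3), it also holds for paths meeting neither set. By (4.4), the $D_{g+f}$-geodesic meets both $I^\delta$ and $J^\delta$.

It thus has a subpath joining $I^\delta$ to $J^\delta$ on which $f=0$. Since $D_{g+f}\le D$, this subpath is also a $D$-geodesic. Its length is the $D_{g+f}$-distance between its endpoints, which is at most $D(I,J)+4\omega_+(\delta)$. By $\mathsf R_2$, it contains $\sigma^\circ$.

**Step 4: conclusion.** Let $G_A$ be the event that $G_0$ holds and that at least half of the length of $\sigma^\circ$ consists of points $u$ with $(g(u+\cdot),\sigma-u)\in\Theta_rA$. Since $\Theta_rA$ is a germ event, $G_A$ is determined by $g|_{B_{1/2}}$. Also $G_A\cup G_{A^c}=G_0\supset\mathsf R$. So we can choose $A_r\in\{A,A^c\}$ with $\mathring{\mathbb P}(G_{A_r})\ge1/4$.

Let $E$ be the set of fields $g'$ whose geodesic $\Gamma'$ from $a$ to $b$ gives length at least $\omega_-(\rho)/6$ to
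$$\{u\in\square:(g'(u+\cdot),\Gamma'-u)\in\Theta_rA_r\}.$$
Near any interior point of $\sigma^\circ$, the function $f$ of Step 3 vanishes and the $D_{g+f}$-geodesic coincides with $\sigma$. Hence on $\mathsf{Near}_S\cap\mathsf R\cap G_{A_r}$ we have $g+f\in E$ for some $f$. By (4.1), (4.2) and (I4),
$$\frac p2\le\sum_f\mathbb P(g+f\in E\mid\mathcal H_S)\le\Big(\sum_fe^{\|f\|_\nabla^2/2}\Big)\,\mathbb P(g\in E\mid\mathcal H_S)^{1/2}.$$
Undoing the rescaling multiplies lengths by $w_S$, which proves the proposition. ∎

**Proof of Theorem 1.** Take $M$ from Lemma 8 with $\varepsilon=1/4$. By (2.1) and (3.1), $\mathbb E[\mu(S)\mid\mathcal H_S]\le Cw_S$ when $S$ is $M$-good. So (3.2) and Proposition 9 give
$$\widehat{\mathbb P}(X_z\in A_{r_k}\mid\mathcal G_k)\ge c/C\quad\text{when $S_k$ is $M$-good}.$$

One of $A$ and $A^c$, call it $A_*$, equals $A_{2^{-j}}$ for a set of $j\in\mathbb N$ of upper density at least $1/2$. This choice does not depend on $a,b,S_0$. By Lemma 8 and Borel–Cantelli, the good generations have lower density at least $3/4$ almost surely. Hence $\widehat{\mathbb P}(X_z\in A_*\mid\mathcal G_k)\ge c/C$ for infinitely many $k$.

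By Lévy's zero–one law, these conditional probabilities converge to $\mathbf 1_{A_*}(X_z)$. So $\widehat{\mathbb P}(X_z\in A_*)=1$.

Now take all rational $a,b$ and all $S_0$. By (I3), every geodesic coincides near each of its interior points with a geodesic between rational points. The theorem follows, with $\tau(A)=1$ if $A_*=A$ and $\tau(A)=0$ otherwise. ∎

## 5. An upper bound, and the local limit

For a field $g$, let $d=D_g(\cdot,\cdot;B_5)$. Let $\mathcal E(g)$ be the set of $d$-geodesics that lie in $\overline{B_3}$ and have both endpoints on $\partial B_3$. We parametrize them at constant speed by $[0,1]$ and allow constant paths. This set is determined by $g|_{B_5}$ modulo constants, and it is compact by Arzelà–Ascoli.

A subpath of length less than $D_g(\partial B_3,\partial B_5)$ is a $D_g$-geodesic. So each nonconstant member of $\mathcal E(g)$ is a finite union of $D_g$-geodesics.

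**Lemma 10.** *For a whole-plane GFF $g$, almost surely there are only finitely many sets $P\cap\overline{B_2}$ with $P\in\mathcal E(g)$.*

*Proof.* By compactness, it suffices to show that $P_n\to P$ implies $P_n\cap\overline{B_2}=P\cap\overline{B_2}$ for large $n$. This is clear if $P$ is constant.

Otherwise, choose $\varepsilon>0$ so that all these paths avoid $\overline{B_2}$ at times outside $[\varepsilon,1-\varepsilon]$. Cover $[\varepsilon,1-\varepsilon]$ by finitely many closed intervals, each interior to a larger interval on which all the paths are $D_g$-geodesics. Apply (I3) on the larger intervals. For large $n$, the image of each smaller interval under either of $P_n$ and $P$ lies on the other path. ∎

Let $\mathcal K(g)$ be the finite family of all unions of these sets. For $K\in\mathcal K(g)$, let $\mu_K$ be the one-dimensional Hausdorff measure of $d$ on $K\cap\square$. For a measurable set $E$ of triples $(g|_{B_6},K,u)$, put
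$$\Pi_g(E)=\sum_{K\in\mathcal K(g)}\int\mathbf 1_E(g,K,u)\,\mu_K(du),\qquad\Psi(E)=\mathring{\mathbb E}\big[\min(L(g),\Pi_g(E))^2\big]^{1/2}.$$
The measure $\Pi_g$ is a.s. finite. By dominated convergence,
$$\Psi(E_N)\to0\quad\text{if, for a.e. $g$, }\mathbf 1_{E_N}\to0\ \ \Pi_g\text{-a.e.}\tag{5.1}$$

Under $\widehat{\mathbb P}$, consider the rescaled triple
$$\Xi_k=\Big(g_{S_k}|_{B_6},\ \tfrac{\Gamma-x_k}{r_k}\cap\overline{B_2},\ \tfrac{z-x_k}{r_k}\Big).$$
The excursions of the rescaled $\Gamma$ into $B_3$ belong to $\mathcal E(g_{S_k})$, so the second entry lies in $\mathcal K(g_{S_k})$. Together with (2.1), this gives, for $S$ of generation $k$,
$$\mu\{z\in S:\Xi_k\in E\}\le w_S\min(L(g_S),\Pi_{g_S}(E)).$$
In (3.2), bound the numerator by (3.1) and the denominator by Proposition 9. We obtain a universal $C_M'$ such that
$$\widehat{\mathbb P}(\Xi_k\in E\mid\mathcal G_k)\le C'_M\Psi(E)\quad\text{when $S_k$ is $M$-good}.\tag{5.2}$$

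**Proof of Theorem 2.** We start with two observations. First, the law of $h$ modulo constants is scale invariant, and Theorem 1 covers all geodesics. Hence
$$\tau(\Theta_s^{-1}A)=\tau(A)\qquad(A\in\mathcal F_0,\ s>0).\tag{5.3}$$
Second, if probability measures $m_1,m_2$ agree on $\mathcal F_0$, then
$$\|m_1-m_2\|_{\mathcal F_R}\to0\quad\text{as }R\to0.\tag{5.4}$$
This classical fact is reverse martingale convergence for the density of $m_1-m_2$ with respect to $m_1+m_2$.

*Construction.* Fix $a,b,S_0$ with $\mathbb E\mu(S_0)>0$, and a free ultrafilter $\mathcal U$ on $\mathbb N$. For $E\in\mathcal F_1$, set
$$m(E)=\lim_{\mathcal U}\frac1n\sum_{k<n}\widehat{\mathbb P}(\Theta_{r_k}X_z\in E).$$
This is a finitely additive probability, invariant under $\Theta_{1/2}$. By (5.3), it equals $\tau$ on $\mathcal F_0$.

Since $B_1(u)\subset B_2$ for $u\in\square$, the condition $(g(u+\cdot),K-u)\in E$ defines a set of triples, which we also call $E$. By Lemma 8 and (5.2), for each $\varepsilon>0$ there is $C_\varepsilon$ such that
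$$m(E)\le\varepsilon+C_\varepsilon\Psi(E)\qquad(E\in\mathcal F_1).$$
If $E_N\downarrow\emptyset$, then (5.1) gives $m(E_N)\to0$. So $m$ is countably additive.

Extend $m$ to $\mathcal F_{2^j}$ by $m(E)=m(\Theta_{2^{-j}}^{-1}E)$. These definitions are consistent. The spaces of pairs on the discs $B_{2^j}$ are standard Borel, and their projective limit is $\Omega$. Kolmogorov's theorem therefore gives a $\Theta_{1/2}$-invariant probability measure $m$ on $\Omega$.

*Uniqueness and scale invariance.* If $m'$ is also $\Theta_{1/2}$-invariant and equals $\tau$ on $\mathcal F_0$, then by (5.4),
$$\|m-m'\|_{\mathcal F_R}=\|m-m'\|_{\mathcal F_{2^{-j}R}}\to0\quad\text{as }j\to\infty.$$
So $m'=m$. By (5.3), this applies to $m'=m\circ\Theta_s^{-1}$, so $m$ is invariant under every $\Theta_s$.

*Convergence.* Let $m'$ be the law of $X^P_z$. By Theorem 1, it equals $\tau$ on $\mathcal F_0$. Hence
$$\|m'\circ\Theta_s^{-1}-m\|_{\mathcal F_R}=\|m'-m\|_{\mathcal F_{sR}}\to0\quad\text{as }s\to0.\qquad∎$$

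## 6. The typical thickness

**Proof of Theorem 3(a).** By (3.3) and the construction of $m$, we have $\int\min(F^2,t)\,dm\le C_0$ for every $t$. So $F\in L^2(m)$. Define
$$\bar F=\int F\,dm,\qquad\alpha_*=\bar F/\log2.$$
By Birkhoff's theorem, $\frac1n\sum_{j<n}F\circ\Theta_{2^{-j}}$ converges $m$-a.s. Its upper limit is $\mathcal F_0$-measurable, so the limit is the constant $\bar F$. Convergence to $\bar F$ is therefore a germ event with $\tau=1$. By Theorem 1, it holds for $X^P_z$ at $\mu_P$-a.e. point of every geodesic.

For $X^P_z$, the sum telescopes to $\int(h_{2^{-n}|v|}(z)-h_{|v|}(z))\,\psi(v)\,dv$. Now (2.2) gives $h_r(z)/\log(1/r)\to\alpha_*$ and $|\alpha_*|\le2<Q$. The other two limits follow from Lemma 7. ∎

For part (b) and Theorem 4 we need a quantitative version.

**Proposition 11.** *For each $\varepsilon>0$ there is a deterministic $c>0$ such that almost surely, for every bulk segment $P_0$ and all sufficiently small dyadic $r$,*
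$$\mu_{P_0}\{z:|h_r(z)/\log(1/r)-\alpha_*|>\varepsilon\}\le r^c.$$

*Proof.* Take $M$ from Lemma 8 with $\varepsilon^2$ in place of $\varepsilon$. For $u\in\square$, let $u_N$ be the centre of the generation-$N$ subsquare of $\square$ containing $u$. Define
$$E_N=\{(g,K,u):|g_{8\cdot2^{-N}}(u_N)-N\bar F|>\varepsilon N\},$$
where $g_s(\cdot)$ denotes a circle average. Then
$$\{\Xi_k\in E_N\}=\{|H_{k+N}-H_k-N\bar F|>\varepsilon N\}\in\mathcal G_{k+N}.$$
Each $K\in\mathcal K(g)$ lies in a finite union of geodesics. So part (a), (2.2) and (5.1) give $\Psi(E_N)\to0$. Fix a universal $N$ with $C'_M\Psi(E_N)\le\varepsilon^2$.

By (5.2), the event $\{S_k\text{ is $M$-good},\ \Xi_k\in E_N\}$ has conditional probability at most $\varepsilon^2$ given $\mathcal G_k$. Apply Azuma's inequality in each residue class modulo $N$. With probability $1-O(e^{-cn})$, for a universal $c>0$, at most $2\varepsilon^2n$ of these events with $k<n$ occur.

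Put $\zeta_k=H_{k+1}-H_k-\bar F$ and $\bar\zeta_k=\frac1N\sum_{j<N}\zeta_{k+j}$. Using Lemma 8 as well, both of the following hold with probability $1-O(e^{-cn})$:

- $|\bar\zeta_k|>\varepsilon$ for at most $3\varepsilon^2n$ indices $k<n$;
- $\sum_{k<2n}\zeta_k^2\le C_1n$, where $C_1$ is universal and does not depend on $\varepsilon$.

For $n\ge N$, the second bound gives $\sum_{k<n}\bar\zeta_k^2\le C_1n$. The sums $\sum_{k<n}\zeta_k$ and $\sum_{k<n}\bar\zeta_k$ differ by at most $2N$ terms $\zeta_j$, with coefficients in $[-1,1]$. By Cauchy–Schwarz, for large $n$,
$$|H_n-H_0-n\bar F|\le\varepsilon n+\sqrt{3\varepsilon^2n\cdot C_1n}+\sqrt{2NC_1n}\le C_2\varepsilon n,$$
where $C_2=2+\sqrt{3C_1}$. We have shown that
$$\mathbb E\,\mu\{z\in S_0:|H_n-H_0-n\bar F|>C_2\varepsilon n\}=O(e^{-cn}).$$
By Markov's inequality and Borel–Cantelli, this measure is a.s. at most $e^{-cn/2}$ for large $n$.

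By (I3), each bulk segment lies on a geodesic with rational endpoints and is covered by finitely many squares $S_0$. Finally, use (2.2) to replace $H_n$ by $h_{r_n}(z)$, and adjust $\varepsilon$ and $c$. ∎

**Proof of Theorem 3(b) and (1.1).** Fix a bulk segment. Let $\mathcal B_n(\varepsilon)$ be the set of its times $t$ with $|h_{2^{-n}}(P(t))/(n\log2)-\alpha_*|>\varepsilon$. Put $q=\xi(Q+3)$, and decrease the constant $c$ of Proposition 11 so that $c<q$.

By Lemma 7 and (2.2), for large $n$, times at distance at most $2^{-qn}$ have images at distance at most $2^{-n}$. By (2.2) again, all times of the segment within $2^{-qn}$ of $\mathcal B_n(2\varepsilon)$ belong to $\mathcal B_n(\varepsilon)$.

By Proposition 11, $\mathcal B_n(2\varepsilon)$ is thus covered by $O(2^{(q-c)n})$ intervals of length $2^{-qn}$. So $\limsup_n\mathcal B_n(2\varepsilon)$ has Hausdorff dimension at most $1-c/q$. Since $P$ is an isometry, and dyadic radii suffice by (2.2), this proves (b).

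The first two assertions of (1.1) follow from (a) and (b). For the third, $\mathcal T^{\alpha_*}$ has full $\mu_P$-measure and $\mu_P$ has local dimension $\delta_*$ almost everywhere, so $\Delta^{\rm Euc}_{\alpha_*}\ge\delta_*$. By Lemma 7, the lower local dimension of $\mu_P$ is at most $\delta_*$ at every interior point of $P$ in $\mathcal T^{\alpha_*}$. This gives the reverse inequality; see [Fal97, Proposition 2.3] for both implications. ∎

## 7. Proof of Theorem 4

Let $\xi'=\xi+\theta$ correspond to another parameter $\gamma'\in(0,2)$. Let $D'$, $L'$ and $w'_S$ be the corresponding objects for the same field $h$. Fix a bulk segment $P_1$ of a $D_h$-geodesic, and a segment $P_0$ in its interior with endpoints $u\ne v$.

For each dyadic square $S$ of side $r$ meeting $P_0$, choose a Jordan curve in $B_{2r}(x_S)$ that surrounds $B_r(x_S)$ and has $D'$-length at most $2w'_SL'(g_S)$. The interiors of these curves cover $P_0$; take a minimal subcover.

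Two Jordan domains that intersect, with neither containing the other, have intersecting boundaries. Since $P_0$ is connected, the curves of the subcover therefore have a connected union. This union comes within $4r$ of both $u$ and $v$. So for small $r$,
$$\tfrac12D'(u,v)\le\sum_{S\cap P_0\ne\emptyset}2w'_SL'(g_S).$$

We have $w'_S=r^{\Lambda(\xi')-\Lambda(\xi)}e^{\theta H_S}w_S$ and $w_S\ell(g_S)\le\mu_{P_1}(B_{2r}(x_S))$. The discs $B_{2r}(x_S)$ have bounded overlap. Applying (2.2) for both parameters gives
$$1\le r^{\Lambda(\xi')-\Lambda(\xi)-o(1)}\int e^{\theta h_r(z)}\mu_{P_1}(dz).\tag{7.1}$$

The integral is at most $r^{-2|\theta|-o(1)}$, so $\Lambda(\xi')-\Lambda(\xi)\le2|\theta|$. By symmetry, $\Lambda$ is $2$-Lipschitz.

By Proposition 11, the integral is also at most
$$r^{-\theta\alpha_*-\varepsilon|\theta|-o(1)}+r^{c-2|\theta|-o(1)}.$$
If $|\theta|\le c/4$, the first term dominates, because $|\alpha_*|\le2$. Then (7.1) gives
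$$\Lambda(\xi+\theta)-\Lambda(\xi)\le\alpha_*\theta+\varepsilon|\theta|.$$
As $\varepsilon$ is arbitrary, this is the claimed inequality. Using both signs of $\theta$ shows that $\alpha_*=d\Lambda/d\xi$ wherever the derivative exists. The integral formula follows from $\Lambda=(2+\gamma^2/2)/d_\gamma$ and $\Lambda(0+)=1$. At $\gamma=\sqrt{8/3}$ we have $\xi=1/\sqrt6$ and $\Lambda=5/6$. ∎

## 8. Proof of Theorem 5

Write $\Delta=\Delta^{\rm Euc}$. By [BK26] and countable stability, every geodesic has Hausdorff dimension $\Delta$. So it suffices to bound the upper box dimension by $\Delta$.

For a whole-plane GFF $g$, let $W(g)=\overline\square\cap\bigcup_{P\in\mathcal E(g)}P$. By Lemma 10, this compact set lies in finitely many geodesics, so its Hausdorff dimension is at most $\Delta$. Let $\mathcal N_n(g)$ be the number of generation-$n$ subsquares of $\square$ that meet $W(g)$.

For a subsquare $S$ of side $r$, let $g_S$ now denote the rescaling of $g$. Passing to excursions in $B_{3r}(x_S)$ shows that
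$$W(g)\cap S\subset x_S+rW(g_S).\tag{8.1}$$

**Lemma 12.** *For each integer $p\ge2$, $\ \limsup_n\frac1n\log_2\|\mathcal N_n\|_p\le\Delta+3/p$.*

*Proof.* Put $a_n=\|\mathcal N_n\|_p$. If the claim fails, then $2^{-sn}a_n$ is unbounded for some $s>\Delta+3/p$. This sequence then has infinitely many record times $n$, at which
$$a_{n-k}\le2^{-sk}a_n\qquad(0\le k\le n).$$
We consider only such $n$. For $S$ of generation $k\le n$, put $V_S=\mathcal N_{n-k}(g_S)/a_n$. Then $\|V_S\|_p\le2^{-sk}$, and $V=V_\square$ has $\|V\|_p=1$.

We first show that $\mathbb P(V>1/2)$ stays bounded away from $0$. By (8.1), $V\le\sum_SV_S$, where the sum is over generation $k$. Expand the $p$-th power to get $V^p\le\Sigma_1+\Sigma_2$. Here $\Sigma_1$ collects the $p$-tuples whose centres are all within $20r$ of the first, with $r=2^{-k}$. By Hölder's inequality, $\mathbb E\Sigma_1\le C_p4^k2^{-skp}$. Since $sp>3$, we can fix $k$ with $\mathbb E\Sigma_1\le1/2$.

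Each tuple in $\Sigma_2$ contains squares $S,S'$ with $|x_S-x_{S'}|>20r$. The variable $V_S$ depends on $g$ modulo constants in $B_{5r}(x_S)$, and $V_{S'}$ depends on $g$ modulo constants outside $B_{10r}(x_S)$.

The two corresponding Gaussian spaces have correlation at most $1/2$. Indeed, in logarithmic polar coordinates the circle average has independent increments, and the angular modes of order $j\geq 1$ are independent Ornstein–Uhlenbeck processes with correlation $e^{-j|t-t'|}$. Nelson's hypercontractive inequality [Jan97, Chapter 5] then gives
$$\mathbb E[\Phi\Phi']\le\|\Phi\|_{3/2}\|\Phi'\|_{3/2}$$
for nonnegative functions $\Phi,\Phi'$ of the two spaces. Hence $\|V_SV_{S'}\|_{2p/3}\le1$.

By Hölder's inequality, $\Sigma_2$ is bounded in $L^q$ uniformly in $n$, where $1/q=1-1/(2p)$. Therefore
$$\tfrac12\le\mathbb E\min(V^p,\Sigma_2)\le2^{-p}+\|\Sigma_2\|_q\,\mathbb P(V>\tfrac12)^{1/(2p)},$$
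so $\mathbb P(V>1/2)\ge c>0$ for all large record times.

By Markov's inequality and a union bound, outside an event of probability $2C^{-p}$, we have $V_S\le C2^{-(s-3/p)j}$ for all $S$ of every generation $j\le n$. Fix $C$ with $2C^{-p}\le c/2$. With probability at least $c/2$, these bounds and $V>1/2$ hold together for infinitely many $n$.

Let $\nu_n$ place mass $1/a_n$ at one point of $W(g)$ in each generation-$n$ square that $W(g)$ meets. Its total mass is $V$, and $\nu_n(S)\le V_S$ by (8.1). On the event above, a subsequential limit is a nonzero measure $\nu$ on $W(g)$ with $\nu(B_\varrho(x))\le C'\varrho^{s-3/p}$ for all $x$ and $\varrho$. So with positive probability $W(g)$ has Hausdorff dimension at least $s-3/p>\Delta$, a contradiction. ∎

We return to the field $h$. Fix $\varepsilon>0$ and an integer $p>\max(2,3/\varepsilon)$. Lemma 12 gives $\|\mathcal N_j\|_p\le C2^{(\Delta+\varepsilon)j}$. By Markov's inequality and Borel–Cantelli, almost surely, for all large $n$,
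$$\mathcal N_{n-k}(g_S)\le2^{(\Delta+2\varepsilon)n}$$
for every $0\le k\le n$ and every dyadic square $S$ of side $2^{-k}$ in a given bounded set.

Let $P$ be any geodesic. Call a dyadic square $S$ of side $r\le1$ *free* if $\overline{B_{3r}(x_S)}$ contains neither endpoint of $P$. For a free square, $P\cap S\subset x_S+rW(g_S)$.

In each generation, only $O(1)$ squares are not free, so only $O(1)$ maximal free squares meet $P$. Hence $P$ meets at most $O(n)\,2^{(\Delta+2\varepsilon)n}$ dyadic squares of side $2^{-n}$. Letting $\varepsilon\to0$ proves Theorem 5. ∎
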